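\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide,enumerate,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Higher connectivity of the fibers of the period map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Calsamiglia, Deroin and Francaviglia proved that the fibers of the period map on the Hodge bundle over Torelli space are connected when the primitive degree is at least three. We show that the lift of a fiber to Teichm\"uller space is $k$-connected as soon as $g\geq 2k+3$, for every injective period with non-dense image and for a residual set of periods. The corresponding isoperiodic leaves thus have the homotopy type of Torelli space in a range that grows linearly with the genus. For $g\geq 5$ their fundamental group is the Torelli group.
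\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Fix a closed oriented surface $\Sigma$ of genus $g\geq 2$ and write $H_1=H_1(\Sigma,\Z)$. Let $\Omega\T_g$ be the bundle of non-zero abelian differentials over Teichm\"uller space. The period map
\[
\Omega\T_g\longrightarrow \operatorname{Hom}(H_1,\C),\qquad \omega\mapsto[\omega],
\]
is a holomorphic submersion, and its values $p$ have positive volume $\vol(p)=\Re p\cdot\Im p$. We denote by $\T(p)$ the fiber over $p$, which has complex dimension $2g-3$. The Torelli group $\I_g$ acts freely on it. The quotient $\mathcal S(p)=\T(p)/\I_g$ is the fiber of the period map over Torelli space $\mathcal S_g=\T_g/\I_g$, and its components cover the leaves of the isoperiodic foliation.

The primitive degree of $p$ is $\vol(p)/\operatorname{area}(\C/p(H_1))$ if $p(H_1)$ is discrete, and $\infty$ otherwise. The main theorem of Calsamiglia, Deroin and Francaviglia \cite[Theorem 1.2]{CDF} states that $\mathcal S(p)$ is connected when this degree is at least three. They also observe that in genus two $\T(p)$ is disconnected for generic $p$.

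Their theorem computes $\pi_0$. In this paper we determine, for generic periods, the homotopy type of $\mathcal S(p)$ up to dimension about $g/2$.

\subsection{Statement of results}

\begin{definition}
A homomorphism $p:H_1\to\C$ of positive volume is \emph{special} if it is injective and its image is not dense in $\C$.
\end{definition}

For instance, $p=b+ia$ is special if it has positive volume, $a$ is rational, and the $2g$ coordinates of $b$ are rationally independent. So special periods are dense among those of positive volume.

\begin{theorem}\label{t:main}
Let $k\geq 0$ and $g\geq 2k+3$. Then $\T(p)$ is $k$-connected
\begin{enumerate}
\item for every special period $p$, and
\item for every $p$ in a residual subset of $\{\vol>0\}$.
\end{enumerate}
\end{theorem}

Equivalently, the map $\mathcal S(p)\to\mathcal S_g$ is $(k+1)$-connected. For $k=0$ the bound on the genus is optimal, by the observation on genus two recalled above. An injective period has trivial stabilizer in $\mathrm{Sp}(2g,\Z)$, so the theorem describes the leaves themselves.

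\begin{corollary}\label{c:leaf}
Let $p$ be an injective period as in Theorem \ref{t:main}, and let $L$ be the leaf of the isoperiodic foliation with period $p$. If $g\geq 5$, then $\pi_1(L)\to\I_g$ is an isomorphism. Moreover
\[
\pi_j(L)=0\quad\text{and}\quad H_j(L,\Z)\simeq H_j(\I_g,\Z)\qquad\text{for }2\leq j\leq (g-3)/2 .
\]
\end{corollary}

By Johnson's theorems \cite{Johnson}, such a leaf has a finitely generated fundamental group and first Betti number $\binom{2g}{3}-2g$. Part of the conclusion passes to all periods of infinite degree.

\begin{corollary}\label{c:all}
Let $g\geq 3$ and $j\leq (g-1)/2$, and suppose that $H_j(\I_g,\Z)$ is finitely generated. Then $H_j(\mathcal S(p),\Z)\to H_j(\I_g,\Z)$ is onto for every $p$ of positive volume and infinite primitive degree.
\end{corollary}

Finite generation holds for $j=1$ by \cite{Johnson}, and in a stable range by \cite{Gaifullin}.

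One would like Theorem \ref{t:main} to hold for every period of large enough primitive degree. We do not prove this, and we do not know whether the residual set has full measure. We do not claim that the bound $2k+3$ is optimal for $k\geq 1$.

\subsection{Strategy of the proof of Theorem \ref{t:main}}
Part (2) follows from part (1) by Baire's theorem. For part (1) we may assume that $p=b+ia$, where $a$ is primitive integral and $b$ is injective. The horizontal and vertical foliations then play different roles.

The horizontal foliation of a form in $\T(p)$ is periodic. Its cylinders give a point of the complex of cycles, with $b$ positive on every curve. We prove that these \emph{positive cycles} form a $(g-3)$-connected complex.

A contraction in this complex can be realized by forms with real period $b$, but their imaginary period is wrong. It can be corrected, without changing the vertical foliation, unless $a$ vanishes on some minimal component of that foliation. The forms with such a component make up \emph{walls}. Walls have real codimension one, so they cannot be avoided by general position. However, they have free faces: a zero can be moved by a Schiffer variation until it reaches the boundary of the component, and there the wall ends. By moving many zeros independently, we show that walls behave homotopically like submanifolds of codimension at least $g/2$.

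The proof uses neither nodal curves nor the connectedness theorem of \cite{CDF}.

\subsection{Notes and references}
In genus two and three, McMullen \cite{McMullen} described the fibers $\mathcal S(p)$ as slices of Siegel space. Winsor \cite{Winsor1,Winsor2} has extended results of \cite{CDF} on connectedness and leaf closures to other strata. We know of no earlier computation of the fundamental group or of the higher homotopy groups of a generic leaf in genus at least four.

The complex of cycles is due to Bestvina, Bux and Margalit \cite{BBM}, and the Morse function we use on it to Hatcher and Margalit \cite{HM}. With this function Minahan \cite{Minahan} proved that the complex of homologous curves is $(g-3)$-acyclic. That complex is now known to be $(g-3)$-connected \cite{Min2}; see also \cite{Min1}. Section \ref{s:cycles} follows the same scheme, and what we add is the positivity constraint. Lemmas \ref{l:sep} and \ref{l:N} are variants of results in \cite{Looijenga,GKR,Minahan}.

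Lemma \ref{l:admissible} is a form of the criterion of Sullivan and Thurston, in the relative version of Minsky and Weiss \cite[Theorem 1.1]{MW}. The idea of pushing discs off the foliations that miss a given curve appears, without any constraint on periods, in Gabai's work on ending laminations \cite{Gabai}.

\subsection{Organization of the paper}
Section \ref{s:cycles} treats positive cycles. Section \ref{s:vertical} relates them to $\T(p)$, and Section \ref{s:walls} deals with the walls. The results stated above are proved in Section \ref{s:proof}. The appendix contains the proof of a lemma of general topology.

\section{The complex of positive cycles}\label{s:cycles}

\subsection{Statement}
Fix a primitive class $x\in H_1$ and a homomorphism $b:H_1\to\R$ with $b(x)>0$. An oriented multicurve is \emph{reduced} if no non-empty subfamily of it is null-homologous. We call the components of its complement \emph{pieces}. A boundary curve of a piece is an \emph{input} if the piece lies on its left, and an \emph{output} otherwise.

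The complex of cycles $\B$ consists of the sums $\sum h_i\gamma_i$ of class $x$, where $h_i>0$ and $(\gamma_i)$ is reduced. We use the following facts from \cite{BBM} and \cite[Section 2]{HM}. The complex $\B$ is contractible and its cells are compact convex polytopes. We name a cell by the multicurve of its interior points. Its tangent space is spanned by the boundaries of the pieces, and its dimension is the number of pieces minus one. Vertices have integer weights.

Let $\B^+\subset\B$ be the subcomplex where $b(\gamma_i)>0$ for every $i$.

\begin{theorem}\label{t:cycles}
The complex $\B^+$ is $(g-3)$-connected.
\end{theorem}

We write $\kappa(X)\geq n$ if $X$ is $(n-2)$-connected; this is no condition for $n\leq 0$. For joins, $\kappa(X*Y)\geq\kappa(X)+\kappa(Y)$. Attaching a cone over a subcomplex with $\kappa\geq n$ is an $(n-1)$-connected inclusion. Applied to a mapping cylinder, this gives Quillen's fiber lemma \cite{Quillen}: a map $f:P\to Q$ of posets of finite height is $(n-1)$-connected provided that
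\begin{equation}\label{eq:quillen}
\kappa\big(f^{-1}(Q_{\leq q})\big)+\kappa(Q_{>q})\geq n\qquad\text{for all }q\in Q .
\end{equation}
The same holds with the orders reversed.

\subsection{Separating curves in a cobordism}
A \emph{cobordism} is a compact oriented surface $W$ whose boundary curves are divided into inputs and outputs, every component having at least one of each. If there are $r$ inputs and $r'$ outputs, put
\[
\mu(W)=\tfrac12\big(|\chi(W)|+r-r'\big).
\]
This number is additive under disjoint union and under composition. If $W$ is connected of genus $h$, then $\mu(W)=h+r-1$. In that case $\Sep(W)$ denotes the poset of non-peripheral curves that separate the inputs from the outputs. The side containing the inputs is the \emph{lower} side.

\begin{lemma}\label{l:sep}
Put $e=\min(r-1,1)$ and $e'=\min(r'-1,1)$. Then $\kappa(\Sep(W))\geq h-1+e+e'$.
\end{lemma}

\begin{proof}
Write $K=h-1+e+e'$. We argue by induction on $|\chi(W)|$. Choose two points on the inputs, on different inputs if $e=1$. Let $A$ be the poset of non-empty systems of arcs joining these two points and having connected complement. Harer's theorem \cite[Theorem 1.4]{Harer1} (see also \cite{Wahl}) says that $A$ is $(2h+e-2)$-connected. In particular $\kappa(A)\geq K$.

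Let $P\subset A\times\Sep(W)^{\mathrm{op}}$ consist of the pairs $(\rho,c)$ with $\rho$ on the lower side of $c$. It suffices to check \eqref{eq:quillen}, with $n=K$, for both projections of $P$.

Suppose that the lower side of $c$ has genus $h_1$. The preimage of $\Sep(W)_{\leq c}$ retracts to the arc poset of that side, which has $\kappa\geq 2h_1+e$. By induction, $\kappa(\Sep(W)_{>c})\geq h-h_1-1+e'$. The sum is at least $K$.

Suppose that $\rho$ has $j$ arcs, so that $\kappa(A_{<\rho})\geq j-1$. The preimage of $A_{\geq\rho}$ retracts to the poset $S_\rho$ of curves above $\rho$. Let $W_\rho$ be $W$ cut along $\rho$. If $W_\rho$ is an annulus, then $j=2h+r-1\geq K+1$. If it has one input and is not an annulus, this input is the least element of $S_\rho$. Otherwise $S_\rho=\Sep(W_\rho)$. The genus of $W_\rho$ is at least $h+e-j$, because an arc between distinct boundary curves does not lower the genus. Hence $\kappa(S_\rho)\geq K+1-j$ in every case.
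\end{proof}

Suppose now that some inputs of $W$ are \emph{marked}. A connected subsurface is \emph{eligible} if it contains two inputs of $W$, or a marked one. For $W$ connected with $r'\geq 2$, let $\mathcal N(W)$ be the subcomplex of the curve complex spanned by the separating curves that have all the outputs on one side and an eligible subsurface on the other, lower, side.

\begin{lemma}\label{l:N}
If $W$ is eligible, then $\kappa(\mathcal N(W))\geq\mu(W)$.
\end{lemma}

\begin{proof}
Write $\mu=\mu(W)$. If $r=1$, or if $r=2$ and nothing is marked, this is Lemma \ref{l:sep}.

Suppose that $r\geq 3$ and nothing is marked. We use induction on $r$. Let $\overline W$ be obtained by capping an input $\gamma$ with a disc. Let $\mathcal N_0\subset\mathcal N(W)$ be spanned by the curves whose lower side contains two inputs other than $\gamma$. The capping map $\mathcal N_0\to\mathcal N(\overline W)$ is a homotopy equivalence, since its fibers are trees \cite{Harer2,KLS}.

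Each remaining curve $c$ has $\gamma$ and exactly one other input on its lower side $W_1$. We add these curves in order of increasing genus $h_1$ of $W_1$. The link of $c$ is then $\Sep(W_1)*\mathcal N(W_2)$, where $W_2$ is the upper side. It has
\[
\kappa\geq h_1+(h-h_1+r-2)=\mu-1 .
\]
The first curve added has $h_1=0$, and its link maps isomorphically to $\mathcal N(\overline W)$. So adding it yields a contractible complex, and adding the others preserves $\kappa\geq\mu$.

Finally let $r\geq 2$, and mark the inputs one at a time. Marking $\gamma$ adds the curves whose lower side has $\gamma$ as its only input. With the same order and notation, and with $c$ unmarked in $W_2$, the link is again $\Sep(W_1)*\mathcal N(W_2)$. It has $\kappa\geq(h_1-1)+(\mu-h_1)=\mu-1$, so $\kappa\geq\mu$ is preserved.
\end{proof}

\subsection{Cuts}
A \emph{cut} $\tau$ of a cobordism $W$ is an isotopy class of multicurves, possibly with peripheral curves, that writes $W$ as a composition of two cobordisms $W^\tau_-$ and $W^\tau_+$. We put $\tau\leq\tau'$ if $\tau'$ is a cut of $W_+^\tau$. The inputs form the least cut $\hat 0$. A cut $\tau\neq\hat0$ is \emph{eligible} if every non-annular component of $W^\tau_-$ is eligible. A cobordism is \emph{merging} if each of its components has a single output.

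A merging cobordism does not increase the number of curves. It also preserves positivity, since each output is homologous to a sum of inputs. This is the reason for the next lemma.

\begin{lemma}\label{l:merging}
Suppose that the non-annular components of $W$ are eligible. Let $\mathcal D$ be a set of eligible cuts with the following property: if $\tau\in\mathcal D\cup\{\hat0\}$, if $\tau'>\tau$ is eligible, and if the cobordism from $\tau$ to $\tau'$ is merging, then $\tau'\in\mathcal D$. Then $\kappa(\mathcal D)\geq\mu(W)$.
\end{lemma}

\begin{proof}
Consider first the poset $\mathcal M(W)\subset\mathcal D$ of eligible cuts with $W_-^\tau$ merging. We claim that $\kappa(\mathcal M(W))\geq\mu(W)$. This poset is homotopy equivalent to the join of those of the components of $W$, so we may assume that $W$ is connected and not an annulus. If $W$ has one output, $\mathcal M(W)$ has a greatest element. Otherwise, send a simplex of $\mathcal N(W)$ to the union of the lower sides of its curves. The simplices sent below a given element of $\mathcal M(W)$ form a cone. So this map is a homotopy equivalence, and Lemma \ref{l:N} proves the claim.

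We now apply \eqref{eq:quillen} to the inclusion $\mathcal M(W)\to\mathcal D$, by induction on $|\chi(W)|$. The fiber at $\tau\in\mathcal D$ is $\mathcal M(W_-^\tau)$. Mark the inputs of $W_+^\tau$ that come from a non-annular component of $W_-^\tau$ or are parallel to a marked input of $W$. Then the non-annular components of $W^\tau_+$ are eligible, and a cut $\tau'>\tau$ is eligible in $W$ if and only if it is eligible in $W_+^\tau$. So the inductive hypothesis applies to $\mathcal D_{>\tau}$. The sum in \eqref{eq:quillen} is therefore at least $\mu(W_-^\tau)+\mu(W_+^\tau)=\mu(W)$.
\end{proof}

\begin{corollary}\label{c:descending}
Let $W$ be a piece of a cell of $\B$, with $r\geq2$ inputs and $r$ outputs. The poset of cuts of $W$ with fewer than $r$ curves has $\kappa\geq\mu(W)$. If the cell lies in $\B^+$, the same is true of the subposet where $b$ is positive on every curve.
\end{corollary}

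\begin{proof}
Replace by an annulus each component of $W_-^\tau$ that has a single input. This operation preserves the order, lowers $\tau$, keeps positivity, and does not increase the number of curves. It therefore retracts either poset to its eligible cuts, no input being marked. Lemma \ref{l:merging} applies to these.
\end{proof}

\subsection{Proof of Theorem \ref{t:cycles}}
Let $w(\sum h_i\gamma_i)=\sum h_i$. This function is affine on cells and takes positive integer values on vertices. The subcomplex $\mathcal C=\{w=1\}$ only involves curves of class $x$, so $\mathcal C\subset\B^+$. We show that $(\B,\mathcal C)$ and $(\B^+,\mathcal C)$ are both $(g-2)$-connected. Since $\B$ is contractible, the theorem follows. The proof is the same for the two pairs, using only positive curves for the second.

Call a cell \emph{flat} if $w$ is constant on it, that is, if each piece has as many inputs as outputs. The \emph{top face} of a cell is the flat face where $w$ is maximal. A piece of a flat cell is \emph{branched} if it has at least two inputs. If there is no branched piece, all the curves are homologous, and the cell lies in $\mathcal C$ because $x$ is primitive.

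Group the cells outside $\mathcal C$ according to the set of branched pieces of their top face. Attach the groups to $\mathcal C$ in order of increasing maximum of $w$, then increasing number of branched pieces, then decreasing total $|\chi|$ of those pieces. In a face of a flat cell the pieces merge, and a union of unbranched pieces is unbranched. Hence every face of a cell belongs to the same group, to an earlier one, or to $\mathcal C$.

Fix a group, with branched pieces $W_1,\dots,W_m$. Their boundary is a flat cell $\sigma$. Its other pieces $B_1,\dots,B_l$ have one input and one output.

A cell containing $\sigma$ subdivides each piece $W$ of $\sigma$ into connected cobordisms, with an acyclic oriented dual graph. Its normal cone along $\sigma$ is a product, over the pieces $W$, of the cones of monotone functions on these graphs modulo constants. For a given $W$ with $r$ inputs, the projectivized cones form a polyhedral complex. This complex is triangulated by the poset of cuts other than the inputs and the outputs, a cut $\tau$ corresponding to the indicator function of $W^\tau_+$. The derivative of $w$ in this direction is the number of curves of $\tau$ minus $r$.

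For $W=B_j$ the derivative is non-negative, and it vanishes exactly on $\Sep(B_j)$. For $W=W_i$, let $D_i$ be the union of the polyhedral cells on which the derivative is negative. Both $D_i$ and the poset of Corollary \ref{c:descending} are deformation retracts of the open set where the derivative is negative. So $\kappa(D_i)\geq\mu(W_i)$.

Conversely, any choice of cells in the $D_i$ and in the $\Sep(B_j)$ defines a polyhedron of weights on which $w\leq w(\sigma)$. This polyhedron is compact, so its multicurve is reduced. Up to homotopy, attaching the group thus amounts to attaching a cone over
\[
\partial\sigma*D_1*\dots*D_m*\Sep(B_1)*\dots*\Sep(B_l).
\]
The numbers $\mu$ of all the pieces of $\sigma$ add up to $g-1$. By Lemma \ref{l:sep}, this join has
\[
\kappa\geq(m+l-1)+\sum_i\mu(W_i)+\sum_j\big(\mu(B_j)-1\big)=g+m-2\geq g-1 .
\]
This proves the theorem. \qed

\section{The vertical foliation}\label{s:vertical}

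Fix an injective homomorphism $b:H_1\to\R$, and put
\[
\E=\{\omega\in\Omega\T_g:\ [\Re\omega]=b\}.
\]

\subsection{Minimal components}
Let $\omega\in\E$. A closed vertical path has zero real period, so it is null-homologous and its imaginary period is zero too. In particular there is no closed vertical leaf and no cycle of upward saddle connections. Let $\Gamma$ be the graph of zeros and vertical saddle connections. The components $D_1,\dots,D_m$ of $\Sigma\setminus\Gamma$ are the minimal components of the vertical flow. Since every cycle of $\Gamma$ is null-homologous, we get an orthogonal splitting
\[
H_1=V_1\oplus\dots\oplus V_m,\qquad V_i=H(D_i),
\]
where $H(\cdot)$ denotes the image of the first homology group in $H_1$.

A \emph{transversal} is a closed curve that avoids the zeros and on which $\Re\omega>0$. Every $D_i$ contains one, so $V_i\neq0$. A curve is \emph{vertical} if its intersection number with the vertical foliation is zero, that is, if its flat geodesic lies in $\Gamma$.

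From now on, subsurfaces are taken up to isotopy, have essential boundary, and have no disc or annulus component. If $R$ has vertical boundary, then $H(R)$ is the sum of some of the $V_i$.

\begin{lemma}\label{l:RT}
Let $T$ be a finite family of closed curves, none of them vertical for $\omega$. There is a largest subsurface $R_T(\omega)$ that has vertical boundary and is disjoint from $T$. For $\omega'\in\E$ close to $\omega$ we have $R_T(\omega')\subset R_T(\omega)$, and $|\chi|$ drops if the inclusion is strict.
\end{lemma}

\begin{proof}
Let $\lambda$ be the measured lamination associated with the vertical foliation. Let $F$ be the subsurface filled by $T$ and the components of $\lambda$ that cross $T$. Its boundary does not cross $\lambda$. A subsurface with vertical boundary that is disjoint from $T$ is disjoint from $F$. So $R_T(\omega)$ is the union of the non-annular components of $\Sigma\setminus F$.

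The leaves that cross $T$ are cut by $T$ into finitely many families of parallel arcs, and these arcs together with $T$ fill $F$. Each family has positive measure and persists near $\omega$, so $F$ can only grow. Finally, a strict inclusion with equal Euler characteristics would make two boundary curves of $R_T(\omega')$ isotopic, contradicting its maximality.
\end{proof}

\subsection{Changing the imaginary period}
A real cohomology class is \emph{positive on $D_i$} if it is positive on the asymptotic cycle of every invariant probability measure of the upward flow on $D_i$. A smooth closed $1$-form $\alpha$ is \emph{admissible} for $\omega$ if $\Re\omega\wedge\alpha>0$ outside the zeros and $\alpha=\varepsilon\,\Im\omega$ near the zeros, for some constant $\varepsilon>0$. Admissible forms make up a convex cone, and their classes are positive on every $D_i$. For such an $\alpha$, the form $\Re\omega+i\alpha$ defines a point of $\E$ with the same vertical foliation as $\omega$.

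\begin{lemma}\label{l:admissible}
A class in $H^1(\Sigma,\{\omega=0\};\R)$ that is positive on every $D_i$ and on every upward saddle connection is represented by an admissible form. So is every absolute class that is positive on every $D_i$, and then the integrals over the vertical saddle connections can be taken arbitrarily small.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the class minus $\varepsilon[\Im\omega]$ is still positive. Represent this difference by a form $\alpha_0$ that vanishes near the zeros, and let $\xi$ be the unit upward vector field. We need a smooth function $u$, supported away from the zeros, with $(\alpha_0+du)(\xi)>-\varepsilon$.

If there is none, the Hahn--Banach theorem gives a probability measure $\nu$ on $\Sigma$ with $\int du(\xi)\,d\nu=0$ for all $u$ and $\int\alpha_0(\xi)\,d\nu\leq-\varepsilon$. Outside the zeros, $\nu$ is finite and invariant under the local flow. It is thus a non-negative combination of length measures on saddle connections and of invariant measures on the $D_i$. This contradicts positivity.

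For the last statement, recall that the cycles of $\Gamma$ are null-homologous and that none of them is directed. So every absolute class has a relative lift with small positive values on the upward edges of $\Gamma$.
\end{proof}

For an affine subspace $A\subset H^1(\Sigma,\R)$, put
\[
\E_A=\{\omega\in\E:[\Im\omega]\in A\},\qquad
U_A=\{\omega\in\E:\text{ some class in $A$ is positive on every }D_i\}.
\]

\begin{lemma}\label{l:retract}
The set $U_A$ is open. There is a homotopy $\rho_t:U_A\to U_A$ that preserves the vertical foliation and satisfies $\rho_0=\mathrm{id}$, $\rho_1(U_A)\subset\E_A$ and $\rho_t(\E_A)\subset\E_A$.
\end{lemma}

\begin{proof}
Represent the points of $\E$ by a continuous family of smooth forms on $\Sigma$. Let $\alpha=\varepsilon\,\Im\omega+\alpha_0$ be admissible for $\omega$, with class in $A$ and with $\alpha_0=0$ near the zeros. Let $\theta$ be a linear choice of closed representatives of $H^1(\Sigma,\R)$ that vanish near the zeros. For $\omega'$ close to $\omega$, the form
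\[
\varepsilon\,\Im\omega'+\alpha_0+\varepsilon\,\theta\big([\Im\omega]-[\Im\omega']\big)
\]
is admissible for $\omega'$ and cohomologous to $\alpha$. So $U_A$ is open, and a partition of unity gives a continuous choice $\alpha(\omega)$ of admissible forms with class in $A$. Take $\rho_t(\omega)=\Re\omega+i\big((1-t)\Im\omega+t\alpha(\omega)\big)$.
\end{proof}

\subsection{A larger space in which spheres contract}\label{ss:larger}
Let $p=b+ia$ have positive volume, with $a$ primitive integral. Define $x\in H_1$ by $x\cdot\delta=a(\delta)$ for all $\delta$, so that $b(x)=\vol(p)>0$. Put $U=U_{\{a\}}$. By Lemma \ref{l:retract}, the inclusion $\T(p)\to U$ is a homotopy equivalence.

Let $U'\subset\E$ be the open set of forms for which $x$ is a positive linear combination of classes of transversals.

\begin{lemma}\label{l:U'}
A form $\omega\in\E$ lies in $U'$ if and only if, for each $i$, either $a$ is positive on $D_i$ or $a(V_i)=0$. For $\omega\in U'$, let $V(\omega)$ be the sum of the $V_i$ with $a(V_i)=0$. Then $V(\omega')\subset V(\omega)$ for $\omega'$ close to $\omega$.
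\end{lemma}

\begin{proof}
Let $\omega\in U'$, and let $T$ be a family of transversals as in the definition. If $T$ meets $D_i$, then $a$ is positive on $D_i$, since invariant measures on $D_i$ have full support. Otherwise $a(V_i)=0$. Thus $V(\omega)=H(R_T(\omega))$, and the last statement follows from Lemma \ref{l:RT}.

Conversely, suppose that the alternative holds. Choose an integral class $a'$ that is positive on every $D_i$ and agrees with $a$ on each $V_i$ with $a(V_i)\neq0$. By Lemma \ref{l:admissible}, it has an admissible representative whose primitive $\Sigma\to\R/\Z$ has a level disjoint from $\Gamma$. This level is a union of transversals, of total class dual to $a'$. Those lying in the components with $a(V_i)\neq0$ have total class $x$.
\end{proof}

In particular $U=\{\omega\in U':V(\omega)=0\}$.

\begin{proposition}\label{p:null}
For $j\leq g-3$, every map $f:S^j\to\T(p)$ is null-homotopic in $U'$.
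\end{proposition}

\begin{proof}
For a cell $\sigma$ of $\B^+$, let $G_\sigma\subset\E$ be the set of forms for which every curve of $\sigma$ is a closed horizontal leaf, up to isotopy. Then $G_\sigma\subset U'$, and $G_\tau\subset G_\sigma$ if $\sigma$ is a face of $\tau$.

We claim that $G_\sigma$ is contractible. Cut a form in $G_\sigma$ along $\sigma$ and extend the half-cylinders to infinity. Each piece becomes a marked punctured Riemann surface carrying a differential with simple poles. Its periods around the poles are the real numbers $\pm b(\gamma)$, and the real parts of all its periods are given by $b$. Each point of the Teichm\"uller space of the piece carries exactly one such differential. To recover the form, we choose the heights of the maximal cylinders in $\R_{>0}^\sigma$ and their twists in $\R^\sigma$. Twisting changes $[\Re\omega]$ affinely, by an arbitrary class that vanishes on all the pieces. So the twists giving $[\Re\omega]=b$ form a non-empty affine space. Thus $G_\sigma$ is a bundle with contractible fibers over a product of Teichm\"uller spaces.

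Since $a$ is integral, a form in $\T(p)$ is a union of horizontal cylinders. Their curves, oriented to the right and weighted by the heights, give a point of $\B^+$. So the open sets $G_\sigma\cap\T(p)$ cover $\T(p)$. Triangulate $S^j$ so that the image of each simplex $\Delta$ lies in one of them. There is a largest cell $\sigma(\Delta)$ with $f(\Delta)\subset G_{\sigma(\Delta)}$, because the union of the multicurves of two such cells is again one. The assignment $\Delta\mapsto\sigma(\Delta)$ reverses inclusions. It thus defines a simplicial map $\varphi:S^j\to\B^+$ of barycentric subdivisions.

By the claim, there is a map $\psi:\B^+\to U'$ that sends each barycentric simplex $\sigma_0\subset\dots\subset\sigma_n$ into $G_{\sigma_0}$. Both $f$ and $\psi\circ\varphi$ send the simplex $\Delta_0\supset\dots\supset\Delta_n$ into the contractible set $G_{\sigma(\Delta_0)}$, so they are homotopic. Finally, $\varphi$ is null-homotopic by Theorem \ref{t:cycles}.
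\end{proof}

\section{Pushing discs off the walls}\label{s:walls}

\subsection{Negligible sets}

\begin{definition}
A locally closed subset $Z$ of a manifold $M$ is \emph{$n$-negligible} if the pair $(N,N\setminus Z)$ is $(n-1)$-connected for every open set $N\subset M$ that contains $Z$ as a closed subset.
\end{definition}

A submanifold of codimension $n$ is an example. The next lemma is proved in the appendix.

\begin{lemma}\label{l:negligible}
Let $Z\subset M$ be locally closed. Each of the following conditions implies that $Z$ is $n$-negligible.
\begin{enumerate}[(a)]
\item $Z$ has a closed subset $Z'$ such that $Z'$ and $Z\setminus Z'$ are $n$-negligible.
\item $Z$ is covered by relatively open sets all of whose finite intersections are $n$-negligible.
\item The preimage of $Z$ in a covering space of $M$ is $n$-negligible.
\item $Z$ lies in a submanifold of codimension $d$ and is $(n-d)$-negligible in it.
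\item $Z$ is a compact convex subset of a chart, and $\dim M\geq n$.
\item For some submersion $\pi:M\to\R$, the set $Z\cap\pi^{-1}(s)$ is $(n-1)$-negligible in $\pi^{-1}(s)$ for all $s$, and $n$-negligible for a dense set of values $s$.
\end{enumerate}
\end{lemma}

\begin{remark}\label{r:filter}
By Lemma \ref{l:RT}, the conditions $|\chi(R_T)|\geq j$ define a finite filtration by closed sets, and $R_T$ is locally constant on the successive differences. By (a) and (b), a set on which $R_T$ is defined is $n$-negligible if the level sets of $R_T$ in it are.
\end{remark}

\subsection{Cores and pinned zeros}
Suppose that both $[\Re\omega]$ and $[\Im\omega]$ are injective. Let $c$ be a multicurve each of whose curves is horizontal or vertical. These curves are null-homologous, so they do not lie in flat cylinders and their geodesics are unique. We call the lifts of these geodesics to the universal cover \emph{lines}. Lines may touch or overlap, but they do not cross.

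Let $Q$ be a \emph{region}, that is, a component of the preimage of $\Sigma\setminus c$. Its \emph{core} $\widehat Q$ is the intersection of the closed half-planes that lie on the side of $Q$ of its boundary lines. Cores are convex and cover the universal cover. A point common to two cores lies on a boundary line of each.

At a zero on a line, the two angles are multiples of $\pi$ and add up to at least $4\pi$. If both exceed $\pi$, the zero is \emph{pinned}. If one equals $\pi$, we count the zero as lying on the opposite side. With this convention, a zero that is pinned on no line \emph{belongs} to a unique region, and it lies in the core of that region.

Under a small deformation in the stratum, a geodesic can leave a zero only towards a side where the angle is $\pi$. Hence, among the forms of a stratum for which the curves of $c$ keep their directions, the pinned zeros and the regions of the other zeros are locally constant.

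A closed geodesic of period zero must reverse its direction, and the zeros where it does so are pinned. Two consecutive ones are distinct in $\Sigma$, since there is no directed cycle. Therefore
\begin{equation}\label{eq:two}
\text{every line contains two pinned zeros with distinct images in }\Sigma .
\end{equation}

\subsection{Moving the zeros of a subsurface}
Let $q$ be a period with $\Re q=b$. For a subsurface $R$, let $\mathcal W(R)\subset\T(q)$ be the closed set where $\partial R$ is vertical.

\begin{proposition}\label{p:boxes}
Let $R$ have total genus $h<g$. Let $Z\subset\mathcal W(R)$ be locally closed, and suppose that whether a form of $\mathcal W(R)$ lies in $Z$ depends only on the cores of $\Sigma\setminus R$, with their marked translation structure. Then $Z$ is $h$-negligible in $\T(q)$.
\end{proposition}

\begin{proof}
A shear fixing the vertical direction replaces $\Im q$ by $\Im q+sb$. We may thus assume that $\Im q$ is injective, so that Lemma \ref{l:RT} also holds for horizontal foliations.

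\medskip
\noindent\emph{First step: layers.}
Put $R_0=R$. Let $R_{j+1}$ be the largest subsurface of $R_j$ whose boundary is horizontal, if $j$ is even, or vertical, if $j$ is odd. It is given by Lemma \ref{l:RT} with $T=\partial R_j$, keeping only the components inside $R_j$. No curve is both horizontal and vertical, so $|\chi(R_j)|$ decreases until $R_j$ is empty. We call $R_j\setminus R_{j+1}$ the $j$-th \emph{layer}. Its \emph{direction} is horizontal for even $j$ and vertical for odd $j$. Lines and cores now refer to $c=\bigcup_j\partial R_j$.

By Remark \ref{r:filter}, applied successively to $R_1,R_2,\dots$, it suffices to treat the part of $Z$ where the sequence $(R_j)$ is a given one. By Lemma \ref{l:negligible} (a), (b), we may also intersect with a component of a stratum of $\T(q)$. If the zeros $z$ have orders $m_z$, this stratum has real codimension
\[
d=\sum_z2(m_z-1).
\]
Let $M$ be its universal cover. Let $Z'\subset M$ be an open and closed subset of the preimage of our set, on which the pinned zeros and the regions of the other zeros are constant. By (b), (c) and (d), it suffices to prove that $Z'$ is $(h-d)$-negligible in $M$.

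\medskip
\noindent\emph{Second step: slicing.}
Choose a pinned zero $z_0$. The relative periods $x_z+iy_z=\int_{z_0}^z\omega$, for $z\neq z_0$, are globally defined on $M$ and are local coordinates. We also put $x_{z_0}=y_{z_0}=0$. We say that $x_z$ and $x_{z'}$ \emph{resonate} if $x_z-x_{z'}\in\Re q(H_1)$, and that $y_z$ and $y_{z'}$ resonate if $y_z-y_{z'}\in\Im q(H_1)$. The first happens when $z$ and $z'$ are joined by a vertical path, and the second when they are joined by a horizontal one.

If $z$ is not pinned and belongs to a layer, its coordinate in the direction of that layer is called \emph{free}. We now fix the values of the coordinates one at a time, starting with all those that are not free. Then, as long as some zero has an unfixed free coordinate while its other coordinate resonates with a fixed coordinate of another zero, we fix that free coordinate.

The process stops at a submanifold $P\subset M$. The zeros that still have an unfixed coordinate are \emph{loose}, and their number is $e=\dim P$. At any stage of the process, let $n$ be the number of fixed coordinates that resonate with an earlier one. We shall prove that, if $Z'\cap P\neq\emptyset$, then
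\begin{equation}\label{eq:final}
Z'\cap P\text{ is $e$-negligible in }P,\qquad\text{and}\qquad e+n+d\geq h .
\end{equation}
When a coordinate is fixed, $n$ increases by at most one, and only for countably many values. So \eqref{eq:final} and a descending induction based on (f) show that $Z'$ is $(h-d-n)$-negligible in the slice at every stage. The initial stage is the desired statement.

\medskip
\noindent\emph{Third step: $Z'\cap P$ is a union of boxes.}
Let $\omega\in Z'\cap P$, and let $z$ be a loose zero, say in a layer $R_j\setminus R_{j+1}$ of horizontal direction. Since $y_z$ resonates with no other fixed coordinate, no horizontal path joins $z$ to a different zero whose $y$-coordinate is fixed. By \eqref{eq:two}, no horizontal path joins it to a horizontal line. By injectivity, no horizontal saddle connection joins it to itself. The symmetric statements hold for loose zeros in layers of vertical direction.

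Lift $z$ to a zero belonging to a region $Q$. Follow each horizontal separatrix until it leaves $\widehat Q$ or hits a zero. We call these segments the \emph{legs} of $z$. A leg has length zero if it starts across a line through the zero.

The legs of $z$ are disjoint from those of any other loose zero $z'$. For $z'$ in a layer of horizontal direction, we have just seen this. Otherwise a common point would lie in two different cores, hence on a line. This line could be neither horizontal, because of $z$, nor vertical, because of $z'$. It follows that the legs of $z$ contain no other zero.

The legs are finite. Indeed, an infinite leg would be dense in a horizontal minimal component contained in the image of $\widehat Q$. The subsurface filled by this component would lie in the $j$-th layer and have horizontal boundary, contradicting the maximality of $R_{j+1}$. So each leg ends on a vertical boundary line of $Q$, and its interior lies in the interior of $\widehat Q$.

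Let $t_z^+$ and $t_z^-$ be the least lengths of a leg going to the right and to the left. For $t\in[-t_z^-,t_z^+]$, move $z$ horizontally by $t$. This is the Schiffer variation that cuts all the legs on one side along a length $|t|$ and reglues them cyclically (see \cite[Section 5]{CDF}). It stays in the stratum, shortens the legs on one side by $|t|$, and lengthens the others by $|t|$.

The cuts reach a line only at the end of a leg, and the flat half-disc beyond that end is left intact. So all the lines remain geodesics with the same directions. The legs of the other loose zeros are unchanged, and so are the cores outside the $j$-th layer. In particular the new form lies in $Z$.

The sequence $(R_i)$ is unchanged too. For even $i$, the subsurface $R_{i+1}$ depends only on $R_i$ and on the horizontal foliation, which has not changed. For odd $i$, its boundary is still vertical, and its maximality depends only on the cores of the $i$-th layer.

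Moving all the loose zeros in this way, we obtain a box
\[
\prod_{z\text{ loose}}[-t_z^-,t_z^+]\subset Z'\cap P ,
\]
and all the points of this box define the same box. We claim that it is a neighborhood of $\omega$ in $Z'\cap P$. We only need to consider the case where, say, $t_z^-=0$. Then $z$ lies on a vertical line and belongs to its right side. The $x$-coordinate of this line is that of a pinned zero, so it is constant on $P$. Since $z$ stays on the same side throughout $Z'$, the coordinate $x_z$ cannot decrease near $\omega$ in $Z'\cap P$. This proves the claim.

Thus $Z'\cap P$ is a disjoint union of relatively open compact boxes. It is $e$-negligible by (b) and (e).

\medskip
\noindent\emph{Fourth step: counting.}
Let $\overline R\subset\Sigma$ be the image of the cores of $R$, for a form in $Z'\cap P$. Its complement is non-empty because $h<g$. Let $Y$ be the metric completion of a component of this complement. Each boundary curve of $Y$ is a closed vertical path, so it reverses its direction at least twice, each time with an interior angle of at least $2\pi$. By the Gauss--Bonnet formula, the interior zeros of $Y$ have total order at most $2\,\mathrm{genus}(Y)-2$. The genera of the surfaces $Y$ add up to at most $g-h$. Hence
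\[
\sum_{z\in\overline R}m_z\geq(2g-2)-\big(2(g-h)-2\big)=2h .
\]

Consider a zero in $\overline R$ that is not loose. Either its free coordinate was fixed because of a resonance, or it lies on a line. By \eqref{eq:two}, in both cases one of its coordinates resonates with a fixed coordinate of another zero. A resonance class of $s\geq2$ fixed coordinates contributes $s-1\geq s/2$ to $n$. So $e+n$ is at least half the number of zeros in $\overline R$, and
\[
e+n+d\geq\sum_{z\in\overline R}\Big(\frac12+2(m_z-1)\Big)\geq\frac12\sum_{z\in\overline R}m_z\geq h .
\]
This completes the proof of \eqref{eq:final}.
\end{proof}

\subsection{Walls}
Let $H_1=V\oplus V^\perp$ be a symplectic splitting with non-zero factors. Its \emph{wall} $Z_V\subset\E$ is the set of forms for which $V$ is the sum of some of the modules $V_i$. Note that $Z_V=Z_{V^\perp}$.

\begin{proposition}\label{p:walls}
For every affine subspace $A\subset H^1(\Sigma,\R)$, the set $Z_V\cap\E_A$ is locally closed and $\lceil g/2\rceil$-negligible in $\E_A$.
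\end{proposition}

\begin{proof}
Exchanging the factors if necessary, assume that $\rank V=2h$ with $h\geq g/2$. For a finite family $T$ of closed curves with classes in $V^\perp$, let $O_T\subset\E$ be the set of forms for which the curves of $T$ are homotopic to transversals and $H(R_T(\omega))\subset V$. It is open by Lemma \ref{l:RT}. These sets cover $Z_V$: it suffices to take a transversal in each $D_i$ with $V_i\subset V^\perp$.

We claim that
\begin{equation}\label{eq:wall}
Z_V\cap O_T=\{\omega\in O_T:\ H(R_T(\omega))=V\}.
\end{equation}
The right-hand side is contained in the left-hand side because $R_T$ has vertical boundary. Conversely, let $\omega\in Z_V\cap O_T$ and $V_i\subset V$. The asymptotic cycle of the area measure on $D_i$ lies in $V\otimes\R$, so its intersection with each curve of $T$ is zero. The transversals therefore miss $D_i$, and $V_i\subset H(R_T(\omega))$. This proves \eqref{eq:wall}. By Lemma \ref{l:RT}, it follows that $Z_V$ is locally closed.

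Applying Lemma \ref{l:negligible} (f) to the coordinates of the submersion $\E_A\to A$, we may assume that $\E_A$ is a single fiber $\T(q)$. By (b), it suffices to treat $Z_V\cap O$, where $O=O_{T_1}\cap\dots\cap O_{T_l}\cap\T(q)$. Put $T=\bigcup T_i$. By Remark \ref{r:filter} and \eqref{eq:wall}, it suffices to treat the sets
\[
Z=\{\omega\in O:\ R_T(\omega)=R\},\qquad\text{where } H(R)=V .
\]

Let us check the hypothesis of Proposition \ref{p:boxes}. On $\mathcal W(R)$, the subsurfaces $R_T$ and $R_{T_i}$ contain $R$. They are thus determined by which curves of $\Sigma\setminus R$ are vertical. Moreover, a lift of a transversal crosses a vertical line at most once. So a transversal homotopic to a curve of $T$ avoids the geodesics of $\partial R$, and its lifts lie in the interiors of cores of $\Sigma\setminus R$. Hence membership in $Z$ depends only on these cores, and $Z$ is $h$-negligible.
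\end{proof}

\section{Proof of the main results}\label{s:proof}

\subsection{Proof of Theorem \ref{t:main} for special periods}
The action of $\mathrm{GL}_2^+(\R)$ induces homeomorphisms between fibers. If $p$ is special, some non-zero real linear form on $\C$ takes integer values on $p(H_1)$. We may therefore assume that $p=b+ia$ with $a$ primitive integral. Since $p$ is injective, $b+sa$ is injective for all but countably many $s$, so we may also assume that $b$ is injective. We are then in the setting of Subsection \ref{ss:larger}.

We claim that the pair $(U',U)$ is $(\lceil g/2\rceil-1)$-connected. By Lemma \ref{l:U'}, the sets
\[
N_h=\{\omega\in U':\ \rank V(\omega)\leq 2h\}
\]
are open, with $N_0=U$ and $N_{g-1}=U'$. The difference $N_h\setminus N_{h-1}$ is the disjoint union of its relatively open subsets $Y_V=\{V(\omega)=V\}$, where $V$ is symplectic of rank $2h$ and $a(V)=0$.

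Fix such a $V$, and let $A$ be the affine space of classes that agree with $a$ on $V^\perp$. Lemma \ref{l:U'} gives
\[
Y_V=Z_V\cap U_A .
\]
The set $N=(N_{h-1}\cup Y_V)\cap U_A$ is an open neighborhood of $Y_V$. Membership in $N$ and in $Y_V$ depends only on the vertical foliation. By Lemma \ref{l:retract}, the pair $(N,N\setminus Y_V)$ is therefore homotopy equivalent to
\[
\big(N\cap\E_A,\ (N\cap\E_A)\setminus Z_V\big).
\]
This pair is $(\lceil g/2\rceil-1)$-connected by Proposition \ref{p:walls}. The space $N_h$ is obtained by gluing the sets $N$ to $N_{h-1}$ along the sets $N\setminus Y_V$. So $(N_h,N_{h-1})$ is $(\lceil g/2\rceil-1)$-connected, which proves the claim.

If $g\geq 2k+3$, then $\lceil g/2\rceil-1\geq k+1$ and $k\leq g-3$. The inclusion $\T(p)\to U'$ is thus $(k+1)$-connected. By Proposition \ref{p:null}, every sphere of dimension at most $k$ in $\T(p)$ is null-homotopic in $U'$, and hence in $\T(p)$. Finally, $\T(p)$ is non-empty because $U'$ contains the sets $G_\sigma$. \qed

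\subsection{Proof of Theorem \ref{t:main} for generic periods}
Since the period map is a submersion, a compact subset of a fiber can be moved continuously to all nearby fibers. So the periods with non-empty fiber form an open set, which is dense by part (1).

Let $j\leq k$. A map $f:S^j\to\T(p)$ extends to a continuous family $F_q:S^j\to\T(q)$, for $q$ in a neighborhood $O$ of $p$. For every pair $(q,f')$ close enough to $(p,f)$, the map $f'$ is homotopic to $F_q$ in $\T(q)$. The space of such pairs is second countable. Hence countably many families $(O,F)$ represent all homotopy classes of $j$-spheres in all fibers.

For each family, the set of $q\in O$ such that $F_q$ is null-homotopic in $\T(q)$ is open. It contains the special periods of $O$, so its complement in $O$ is nowhere dense. Outside the union of these countably many nowhere dense sets, every non-empty fiber is $k$-connected. \qed

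\subsection{Proof of the corollaries}
The map $\mathcal S(p)\to\mathcal S_g$ classifies the covering $\T(p)\to\mathcal S(p)$, so its homotopy fiber is $\T(p)$. If $p$ is injective and $\mathcal S(p)$ is connected, then $\mathcal S(p)$ is the leaf of period $p$. This gives Corollary \ref{c:leaf}.

For Corollary \ref{c:all}, consider the set of periods $p$ such that $H_j(\mathcal S(p),\Z)\to H_j(\I_g,\Z)$ is onto. It is invariant under $\mathrm{Sp}(2g,\Z)$. It is open, because finitely many generating cycles can be moved to nearby fibers. It contains every special period, by Theorem \ref{t:main}.

Now let $p$ have infinite degree. By Kapovich's theorem \cite{Kapovich}, \cite[Proposition 3.10]{CDF}, up to the action of $\mathrm{GL}_2^+(\R)$, the closure of the orbit of $p$ contains all the periods of the same volume with primitive integral imaginary part. Some of these are special. So the orbit of $p$ meets our open invariant set, and $p$ belongs to it. \qed

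\section{Appendix: proof of Lemma \ref{l:negligible}}

If $N'\subset N$ is an open neighborhood of $Z$, then $N$ is the union of the open sets $N'$ and $N\setminus Z$. So $(N,N\setminus Z)$ is at least as connected as $(N',N'\setminus Z)$, and we may shrink $N$ freely.

Items (a) and (c) are immediate, and (e) follows by taking $N$ convex. For (b), write the sets of the cover as $Z\cap O_i$, and cover $N$ by $N\setminus Z$ and the sets $N\cap O_i$. The inclusion $N\setminus Z\to N$ is $(n-1)$-connected over all finite intersections of this cover, so it is $(n-1)$-connected \cite[Section 6.7]{tomDieck}. For (d), take for $N$ a tubular neighborhood of an open subset $N_0$ of the submanifold. Up to homotopy, $N_0$ is built from $N_0\setminus Z$ with cells of dimension at least $n-d$. Then $N$ is built from $N\setminus Z$ with the products of these cells by a normal disc.

It remains to prove (f). Let $f:(D^j,\partial D^j)\to(N,N\setminus Z)$, with $j\leq n-1$. The local flow of a vector field lifting $\partial_s$ moves compact subsets of a level of $\pi$ to nearby levels. If $j=0$, we move the point to a level in the dense set and push it off $Z$ there.

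If $j\geq1$, we use the flow to perturb $f$ so that $\phi=\pi\circ f$ is piecewise linear for some triangulation and injective on its vertices. The levels $K_s=\phi^{-1}(s)$ are then polyhedra of dimension at most $n-2$. So $f|_{K_s}$ can be pushed off $Z$ inside $N\cap\pi^{-1}(s)$, relative to $\partial D^j$. By the flow and the homotopy extension property, this homotopy extends to the preimage of an interval around $s$. The extension preserves the levels, fixes $\partial D^j$, and ends outside $Z$.

Cover the image of $\phi$ by finitely many such intervals. Subdivide it accordingly, at values $s_i$ that lie in the dense set and are not values at vertices. Along $K_{s_i}$, the two adjacent homotopies combine into a map
\[
K_{s_i}\times[-1,1]\longrightarrow N\cap\pi^{-1}(s_i)
\]
that avoids $Z$ on the boundary. Inserting these maps as collars along the $K_{s_i}$, we obtain a map homotopic to $f$ that meets $Z$ only in the collars. The collars have dimension at most $n-1$, so each of them can be pushed off $Z$ inside its level, relative to its boundary. \qed

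\end{document}
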